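# Power decay for multilinear oscillatory integrals: the question of Christ, Li, Tao and Thiele

Claude

*Autonomous unpublished manuscript*

**Abstract.** Christ, Li, Tao and Thiele asked whether a multilinear oscillatory integral has power decay whenever its polynomial phase is nondegenerate. We show that the answer is no, already for a quadratic phase and seven linear forms on ℝ³. We also identify the correct criterion. For real-analytic phases, it characterizes power-law sublevel set bounds for arbitrary projections, and power decay for pairwise transverse projections. For projections with algebraic coefficients it coincides with nondegeneracy.

## 1. Introduction

Let $\pi_j:\mathbb R^m\to\mathbb R^{\kappa_j}$, $1\le j\le n$, be surjective linear maps with kernels $H_j$. Let $\phi$ be a real-valued, real-analytic function on a connected open set $U\subset\mathbb R^m$. We study two properties.

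**(O) Power decay.** For every compact $K\subset U$ there are $C,\gamma>0$ such that, for all $\eta\in C^1$ supported in $K$, all $f_j\in L^\infty$ and all $\lambda\in\mathbb R$,
$$\Big|\int e^{i\lambda\phi(x)}\prod_j f_j(\pi_jx)\,\eta(x)\,dx\Big|\le C\|\eta\|_{C^1}(1+|\lambda|)^{-\gamma}\prod_j\|f_j\|_\infty .$$

**(S) Sublevel bound.** For every compact $K\subset U$ there are $C,\gamma>0$ such that, for all measurable real $g_j$ and all $\varepsilon>0$,
$$\Big|\Big\{x\in K:\Big|\phi(x)-\sum_j g_j(\pi_jx)\Big|\le\varepsilon\Big\}\Big|\le C\varepsilon^\gamma .$$

Property (O) implies (S). Indeed, take $\eta\ge 1_K$ and a Schwartz function $\chi\ge1_{[-1,1]}$, and apply Fourier inversion to $\chi$ in $\int\eta\,\chi\big((\phi-\sum g_j\circ\pi_j)/\varepsilon\big)$.

A polynomial is *degenerate* if it equals $\sum p_j\circ\pi_j$ for some polynomials $p_j$. In that case both properties fail. Christ, Li, Tao and Thiele [1] asked:

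> Is the power decay property equivalent to nondegeneracy, for real-valued polynomials?

### Previous results

A positive answer was known in the following cases:

- all $\kappa_j=m-1$, or more generally "simply nondegenerate" phases [1];
- all $\kappa_j=1$, in general position, with $n<2m$ [1];
- generic maps with $2\max\kappa_j+\sum\kappa_j\le2m$ (Christ [3]);
- certain trilinear forms (Christ and Oliveira e Silva [5]);
- further special examples, including some with six forms on $\mathbb R^3$ (Dong, Maldague and Villano [6]).

For arbitrary *rational* maps, Christ [2] proved that the sublevel sets of a nondegenerate polynomial have measure $o(1)$, using the multidimensional Szemerédi theorem. He asked whether a power law holds. He also left open whether nondegeneracy always has a "finite witness". The 2003 arXiv version of [1] states (S) for all nondegenerate polynomials, but [2] treats this as open, and we show below that it is false.

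### New results

A *cycle* is a finitely supported function $c:\mathbb R^m\to\mathbb R$ whose sum over every fibre of every $\pi_j$ is zero. The image of a cycle under $s\mapsto x+ts$ is again a cycle. Put
$$\phi_{c,k}(x)=\frac1{k!}\sum_s c(s)\,(s\cdot\nabla)^k\phi(x).$$
This is the coefficient of $t^k$ in $\sum_s c(s)\phi(x+ts)$. Call $\phi$ *resonant* if every $\phi_{c,k}$ vanishes on $U$.

A polynomial $P$ is resonant exactly when $\sum c(s)P(s)=0$ for all cycles. For polynomials, nonresonance is therefore Christ's finite witness condition.

**Theorem A.**

1. If $\phi$ is resonant, then (S) and (O) fail on every nonempty open subset of $U$.
2. If $\phi$ is nonresonant, then (S) holds.
3. If $\phi$ is nonresonant and
$$H_i+H_j=\mathbb R^m\quad\text{for all }i\ne j,\tag{T}$$
then (O) holds.

**Theorem B.**

1. If the matrices $\pi_j$ have algebraic entries, then a polynomial is resonant if and only if it is degenerate.
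2. Let $u>0$ be transcendental and $t_j=(u+j)^{-1/2}$. For the seven forms $x+t_jy+t_j^2z$ on $\mathbb R^3$, $1\le j\le7$, the phase $y^2$ is nondegenerate and resonant.
3. Let $t\notin\{0,1\}$, and consider the four maps $x,\ y,\ x+y,\ x+ty$ on $\mathbb R^2\times\mathbb R^2$. The phase $x_1y_2-x_2y_1$ is nondegenerate. It satisfies (O) if and only if $t$ is algebraic.

Thus the question of [1] has a negative answer, and so does the finite witness question of [2]. The power law asked for in [2] holds for all rational, and even all algebraic, maps.

Condition (T) places no restriction on $n$. It covers every family of linear forms, after merging proportional ones, and every family in general position with $\kappa_j\le m/2$. For these families Theorem A characterizes power decay completely. I do not prove A(3) without (T), and the counterexamples do not exclude decay slower than every power.

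### Method and credit

The passage from polynomial to analytic phases draws on Lukkarinen's theorem [7] that, under a regularity assumption, an analytic dispersion relation gains a power in the crossing integral unless it is constant on a hyperplane. His argument has three parts:

- An exact obstruction is thickened to give a lower bound.
- In its absence, analyticity and compactness give a uniformly nonvanishing derivative of bounded order.
- After localization, several points are moved together along a direction that freezes the troublesome factors. This leaves a one-variable polynomial estimate.

We follow the second step in Section 2, and the localization in the proofs of A(2) and A(3). The thickening in Section 3 and the moving of points in Section 5 resemble his other steps. The additional work is to identify the obstruction, to find enough movable configurations inside an arbitrary sublevel set, and to pass from (S) to (O).

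Lemma 2 is a higher-dimensional relative of the pentagon count of Gishboliner, Shapira and Wigderson [8]. It is applied through the usual simplex encoding of the multidimensional Szemerédi theorem. A discrete counterpart of A(2), exponential parallel repetition for multiplayer XOR games, was recently proved with Cauchy–Schwarz arguments by Braverman and Minzer [9]. Section 6 uses Christ's reduction to sublevel sets of gradients [4], and dual functions and degree lowering in the spirit of Peluse and Prendiville [10]. Lemma 4 is related to a bilinearity inequality of Manners [11].

All measurable functions may be taken to be Borel. We write $[x]$ for the unit mass at $x$.

## 2. Uniform finite type

**Lemma 1.** If $\phi$ is nonresonant, every compact $K\subset U$ is covered by the interiors of finitely many closed cubes $Q\subset U$ with the following property. For each $Q$ there are a cycle $c$ and $k\ge1$ with $\inf_Q|\phi_{c,k}|>0$.

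*Proof.* Suppose all $\phi_{c,k}$ vanish at some point $x_0$. Then every cycle annihilates every homogeneous Taylor term $T_k$ of $\phi$ at $x_0$. Hence $\sum c(s)T_k(y+ts)=0$ for all $y,t$.

Summing over $k$ gives $\sum c(s)\phi(x_0+y+ts)=0$ for small $y,t$. So each $\phi_{c,k}$ vanishes near $x_0$, and by analyticity on all of $U$. This is a contradiction.

Thus at each point some $\phi_{c,k}$ is nonzero, and $k\ge1$ because $\sum c(s)=0$. Continuity and compactness finish the proof. ∎

## 3. Thickening a resonance: proof of A(1)

Fix $x_0\in U$ and $0<\alpha<1$. We construct a finite set that nearly fills a small ball and has well-separated projections.

**Step 1: an almost invariant set of digits.** Let $L_r\subset\mathbb R$ be the additive group generated by $1$ and all products of at most $r$ entries of the matrices $\pi_j$. It is free abelian, and its rank $d_r\ge 1$ grows at most polynomially in $r$. So we can fix $r$ with $d_{r+1}<(1+\alpha)d_r$.

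Fix bases of $L_r$ and $L_{r+1}$. Let $A\subset L_r$ consist of the elements with coordinates in $[-N,N]$. Let $A'\subset L_{r+1}$ consist of those with coordinates in $[-C_0N,C_0N]$. For a suitable $C_0$ independent of $N$,
$$A-A\subset A',\qquad \pi_j(A^m-A^m)\subset (A')^{\kappa_j}.$$
Fix $N$ so large that $2\le|A|\le|A'|\le|A|^{1+\alpha}$.

**Step 2: separation.** Let $\ell$ be a large integer. The constants below do not depend on $\ell$. Choose $\theta$ uniformly in $[0,1]^\ell$. For each nonzero $a\in(A')^\ell$, the probability that $|\theta\cdot a|<\varepsilon$ is at most $C_1\varepsilon$.

Take $\varepsilon=|A'|^{-\ell}/(2C_1)$. By the union bound we can fix $\theta$ with $|\theta\cdot a|\ge\varepsilon$ for all such $a$. Put
$$\rho=\varepsilon^\alpha,\qquad S=\{\rho\,\theta\cdot a:a\in A^\ell\}^m\subset\mathbb R^m .$$
The set $S$ has $|A|^{\ell m}$ points and lies within $O(\rho\ell)$ of the origin. Distinct points of $S$ are at least $\rho\varepsilon$ apart. The same holds for distinct points of each $\pi_jS$.

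**Step 3: thickening.** Let $T$ be the Taylor polynomial of $\phi(x_0+\cdot)$ of a fixed degree $D\ge2/\alpha$. By resonance, every cycle annihilates $T$. By finite-dimensional duality, there are functions $h_j$ on $\pi_jS$ with $T=\sum h_j\circ\pi_j$ on $S$.

For $y\in\pi_jS$, let $g_j=h_j(y)$ on the open ball of radius $\rho\varepsilon/2$ about $\pi_jx_0+y$. Let $g_j=0$ elsewhere. If $x$ is within a small constant times $\rho\varepsilon$ of $x_0+S$, then for large $\ell$,
$$\Big|\phi(x)-\sum g_j(\pi_jx)\Big|\le C\rho\varepsilon+C(\rho\ell)^{D+1}\le\varepsilon .$$
These points $x$ form a set of measure $\gtrsim(|A|^\ell\rho\varepsilon)^m\gtrsim\varepsilon^{2\alpha m}$.

As $\ell\to\infty$, we have $\varepsilon\to0$ and this set shrinks to $x_0$. Since $\alpha$ is arbitrary, (S) fails on every ball about $x_0$. Hence (O) fails too. ∎

## 4. Proof of Theorem B

**Part 1.** Degenerate polynomials are clearly resonant. For the converse, first let the $\pi_j$ be rational.

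In the group ring $\mathcal R=\mathbb R[\mathbb Z^m]$, let $I_j$ be the kernel of pushforward by $\pi_j$. It is generated by the elements $[v]-[0]$ with $v\in H_j\cap\mathbb Z^m$. Every element of $\bigcap I_j$ is a cycle.

The completion of $\mathcal R$ at its augmentation ideal is $\widehat{\mathcal R}=\mathbb R[[\xi_1,\dots,\xi_m]]$, via $[v]\mapsto e^{v\cdot\xi}$. The ideal $I_j\widehat{\mathcal R}$ is generated by the linear forms $v\cdot\xi$ with $v\in H_j$. The completion of a Noetherian ring is flat, and flat extension commutes with finite intersections of ideals [12, Theorems 8.8 and 7.4]. Therefore
$$\Big(\bigcap I_j\Big)\widehat{\mathcal R}=\bigcap I_j\widehat{\mathcal R}.$$
Let $\widehat{\mathcal R}$ act on polynomials by $\xi=\nabla$, so that $[v]$ acts by translation. A resonant $P$ is killed by $\bigcap I_j$, and hence by $\bigcap I_j\widehat{\mathcal R}$.

Every linear functional on polynomials has the form $p\mapsto w(\nabla)p(0)$ with $w\in\widehat{\mathcal R}$. It vanishes on all polynomials $p\circ\pi_j$ exactly when $w\in I_j\widehat{\mathcal R}$. To see this, use coordinates in which $\pi_j$ is a coordinate projection. So every functional that vanishes on the degenerate polynomials vanishes on $P$. Thus $P$ is degenerate.

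Now let the entries lie in a number field $F\subset\mathbb R$. The algebra $\mathcal F=F\otimes_{\mathbb Q}\mathbb R$ is a product of fields, and $\iota(a\otimes x)=ax$ is the projection onto one factor. Let $\sigma:\mathbb R\to\mathcal F$ be the inclusion of that factor.

The matrices $\pi_j$ define maps $\tilde\pi_j:\mathcal F^m\to\mathcal F^{\kappa_j}$, which are rational in a $\mathbb Q$-basis of $F$. Applying $\iota$ and $\sigma$ coordinatewise, we have
$$\iota\tilde\pi_j=\pi_j\iota,\qquad \tilde\pi_j\sigma=\sigma\pi_j,\qquad \iota\sigma=\mathrm{id}.$$
The first identity shows that $\iota$ maps cycles to cycles. So if $P$ is resonant, then $P\circ\iota$ is resonant. The rational case gives $P\circ\iota=\sum p_j\circ\tilde\pi_j$. Composing with $\sigma$ gives $P=\sum(p_j\circ\sigma)\circ\pi_j$.

**Part 2.** The operator $\partial_y^2-\partial_x\partial_z$ kills every polynomial in $\pi_j=x+t_jy+t_j^2z$, but does not kill $y^2$. So $y^2$ is nondegenerate.

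A *derivation* of $\mathbb R$ is an additive map $D:\mathbb R\to\mathbb R$ with $D(ab)=aDb+bDa$. Its value at one transcendental number can be prescribed: define it on a transcendence basis and extend over the algebraic extension. Choose $D$ with $Du=-2$. Then $Dt_j=t_j^3$, and for all real $x,y,z$,
$$D(\pi_j)-2t_j^2\pi_j=Dx+t_jDy+t_j^2(Dz-2x)-t_j^3y .$$
The square of the right side is a polynomial of degree at most six in $t_j$. Its coefficients do not depend on $j$, and the coefficient of $t_j^6$ is $y^2$. Lagrange interpolation gives
$$y^2=\sum_{j=1}^7h_j(x+t_jy+t_j^2z),\qquad h_j(v)=\frac{(Dv-2t_j^2v)^2}{\prod_{i\ne j}(t_j-t_i)} .$$
Cycles annihilate $h_j\circ\pi_j$ whether or not $h_j$ is measurable. Hence $y^2$ is resonant.

**Part 3.** Write $x\wedge y=x_1y_2-x_2y_1$. The operator $\partial_{x_1}\partial_{y_2}-\partial_{x_2}\partial_{y_1}$ kills every polynomial in $ax+by$, but does not kill $x\wedge y$. So the phase is nondegenerate.

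Condition (T) holds. For algebraic $t$, property (O) therefore follows from Part 1 and A(3), which is proved in Section 6.

For transcendental $t$, choose a derivation with $Dt=1$. Apply it coordinatewise and set $h(v)=v\wedge Dv$. Since $D(x+ty)=Dx+tDy+y$, expanding gives
$$x\wedge y=h(x+ty)-t\,h(x+y)+(t-1)h(x)+(t-t^2)h(y).$$
So the phase is resonant, and A(1) applies. ∎

## 5. Sublevel sets

### A counting lemma

Let $I=[-\frac12,\frac12]$ and $\Sigma_\theta=\{t\in I^r:\sum t_i=\theta\}$. Give $\Sigma_\theta$ Lebesgue measure in any $r-1$ of the coordinates. The choice of coordinates does not matter. For $r=1$, use counting measure.

Let $\mathrm{pr}_i$ delete the $i$th coordinate. For compact $A\subset\Sigma_\theta$, call a finitely supported signed measure $\nu$ on $\mathbb R^r$ *$A$-admissible* if each marginal $(\mathrm{pr}_i)_*\nu$ is supported in $\mathrm{pr}_iA$.

We define measures $\nu_0^r,\dots,\nu_r^r$ on $\mathbb R^r$, depending on $t\in I^r$ and on parameters $\tau=(\tau_{l,q})_{0\le l<q\le r}$ in $I$. Start with $\nu^0_0=1$, and put
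$$\nu^r_l=\nu^{r-1}_l\otimes\big([t_r]-[\tau_{l,r}]\big)\quad(0\le l<r),\qquad \nu^r_r=\sum_{l=0}^{r-1}\nu_l^{r-1}\otimes[\tau_{l,r}].$$
The following facts are immediate by induction:

- $\sum_l\nu^r_l=[t]$.
- For $l\ge1$, the measure $\nu_l^r$ does not depend on $t_l$.
- All marginals of $\nu_0^r$ vanish.
- $\nu^r_r$ has total mass $1$ and total variation at most $3^r$.

**Lemma 2.** The set of $(t,\tau)$ with $t\in A$ for which all the $\nu_l^r$ are $A$-admissible has measure $\gtrsim_r|A|^{r!}$.

*Proof.* For $r=1$ and $A\neq\emptyset$, every measure is admissible. Let $r\ge2$ and $A^y=\{t':(t',y)\in A\}$. Write $\tau'$ for the parameters with $q<r$.

Let $\Omega$ be the set of $(t,\tau')$ with $t\in A$ for which every $\nu^{r-1}_l$ is $A^{t_r}$-admissible. By induction and Jensen's inequality, its measure $\beta$ satisfies $\beta\gtrsim|A|^{(r-1)!}$.

For $1\le l<r$ put
$$Y_l=\{y\in I:\ \nu^{r-1}_l\text{ is }A^y\text{-admissible}\}.$$
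This set depends on neither $t_l$ nor $t_r$, and on $\Omega$ it contains $t_r$. Use $(t_i)_{i\ne l}$ as coordinates on $\Sigma_\theta$, and integrate first in $t_r$. This shows that the part of $\Omega$ where $|Y_l|<\beta/2r$ has measure at most $\beta/2r$. So on at least half of $\Omega$, all the $Y_l$ have measure at least $\beta/2r$.

At such a point choose $\tau_{l,r}\in Y_l$ for $1\le l<r$, and choose any $\tau_{0,r}\in I$. The resulting set of $(t,\tau)$ has measure $\gtrsim\beta^r$.

On this set, each $\nu_l^{r-1}$ is $A^y$-admissible both for $y=t_r$ and for $y=\tau_{l,r}$. So the marginals with $i<r$ of every $\nu^r_l$ have the required support. The $r$th marginal is zero for $l<r$. For $l=r$ it equals $[\mathrm{pr}_rt]$, which is supported in $\mathrm{pr}_rA$. ∎

### Moving the configuration

For a polynomial map $\zeta$ of degree at most $d$, let $\zeta^{\rm top}$ be its homogeneous part of degree $d$.

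**Proposition 3.** Fix $s_1,\dots,s_r\in\mathbb R^m$, vectors $v_1,\dots,v_r\in\mathbb R^q$, an integer $d\ge0$ and a ball $B\subset\mathbb R^m$. Let $g:\mathbb R^m\to\mathbb R^q$ be Borel and satisfy
$$\sum_i v_i\cdot g(x+\sigma s_i)=0\qquad\text{for all }x\in\mathbb R^m,\ \sigma\in\mathbb R.\tag{1}$$
Let $\zeta:\mathbb R^m\to\mathbb R^q$ be a polynomial map of degree at most $d$ with $|\sum v_i\cdot\zeta^{\rm top}(s_i)|\ge R>0$. Then
$$|\{x\in B:|\zeta(x)-g(x)|\le1\}|\le CR^{-\gamma},$$
where $C,\gamma>0$ depend only on the fixed data.

*Proof.* By appending a point, we may assume that $r\ge2$, $s_r=0$ and $v_r=0$. Let $E$ be a compact subset of the sublevel set. By Fubini's theorem there is $x_0$ such that
$$A=\Big\{t\in\Sigma_0:\ x_0+\sum t_ls_l\in E\Big\}$$
has measure $\gtrsim|E|$.

For $t\in\mathbb R^r$ define
$$p_i(t)=x_0+\sum_lt_l(s_l-s_i),\qquad \psi_i(t)=v_i\cdot(\zeta-g)(p_i(t)).$$
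These do not depend on $t_i$. For $t\in A$ we have $p_i(t)\in E$. Hence $|\psi_i(t)|\le|v_i|$ whenever $\mathrm{pr}_it\in\mathrm{pr}_iA$.

By (1) with $\sigma=-\sum t_l$, the contributions of $g$ cancel:
$$\sum_i\psi_i(t)=\sum_iv_i\cdot\zeta(p_i(t))=:\Psi(t).$$
So the polynomial $Z(t_1,\dots,t_{r-1},\tau)=\int\Psi\,d\nu^r_r$ satisfies $|Z|\le C$ whenever $\nu_r^r$ is $A$-admissible. By Lemma 2, this happens on a subset of the unit cube of measure $\gtrsim|E|^{r!}$.

Now add the same number $y$ to $\tau_{0,r},\dots,\tau_{r-1,r}$. This translates $\nu^r_r$ by $ye_r$, and $p_i(t+ye_r)=p_i(t)-ys_i$. Since $\nu^r_r$ has mass one, on every line in this direction $Z$ is a polynomial of degree $d$ in $y$. Its leading coefficient is $(-1)^d\sum v_i\cdot\zeta^{\rm top}(s_i)$.

If $d\ge1$, factoring this polynomial shows that $|Z|\le C$ forces $y$ to lie within $(C/R)^{1/d}$ of one of its $d$ complex roots. Thus $|E|^{r!}\lesssim R^{-1/d}$. If $d=0$, then $|E|=0$ once $R>C$. Inner regularity finishes the proof. ∎

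### Proof of A(2)

It suffices to treat small $\varepsilon$ and one cube $Q$ from Lemma 1, with its $c$ and $k$. Divide $Q$ into cubes $x_0+\rho[0,1]^m$ with $\rho\asymp\varepsilon^{1/(k+1)}$.

Let $T$ be the Taylor polynomial of $\phi(x_0+\cdot)$ of degree $k$. If $x\in[0,1]^m$ and $x_0+\rho x$ lies in the sublevel set, then
$$\Big|T(\rho x)-\sum g_j(\pi_jx_0+\rho\pi_jx)\Big|\le C\varepsilon .$$
Divide by $C\varepsilon$, and apply Proposition 3 to the support of $c$ with $v_s=c(s)$. Condition (1) holds because $c$ is a cycle. We may take
$$R\asymp|\phi_{c,k}(x_0)|\rho^k/\varepsilon\gtrsim\rho^{-1}.$$
So the sublevel set occupies a proportion $O(\rho^\gamma)$ of each small cube. Summing over the cubes proves (S). ∎

## 6. Oscillatory integrals

Assume (T). We show that, at polynomial cost, the arbitrary functions can be replaced locally by plane waves. Proposition 3 then applies to their frequencies.

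Fix $w\in C_c^\infty(\mathbb R^m)$ with $w\ge0$ and $\int w=1$. In Lemma 4 and Proposition 5, *bounded* means bounded in terms of $w$ and the $\pi_j$. A function is *tame* if it is Borel, bounded, and supported in a ball of bounded radius about the origin.

### Lowering the degree by dilation

For tame $G$ on $\mathbb R^\kappa$, put $\Delta_tG(u)=G(u+t)\overline{G(u)}$ and
$$b_r^G(t)=\int\Delta_{t_1}\cdots\Delta_{t_r}G(u)\,du,\qquad E_r(G)=\int|b^G_r|^2=\int b^G_{r+1}.$$
Thus $E_r$ is a power of the Gowers $U^{r+1}$ norm. By Plancherel's theorem, $E_1(G)\asymp\int|\widehat G|^4\lesssim\|\widehat G\|_\infty^2$.

**Lemma 4.** Let $2\le r\le n+1$. For $z=(z_1,\dots,z_{2^r})$ put
$$G_z(u)=G(u)\,\overline{G(2u+z_1)}\prod_{i=2}^{2^r}G(u+z_i).$$
Then $G_z=0$ unless $z$ is bounded, and $\int E_{r-1}(G_z)\,dz\gtrsim E_r(G)^C$.

*Proof.* The first claim follows from the support of $G$. Write $b=b_r^G$. Integrating first in $z$ and then in $u$ gives
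$$\int E_{r-1}(G_z)\,dz=\int b(t)^{2^r}\,\overline{b(2t)}\,dt.\tag{2}$$

Let $\beta_1,\beta_2$ be tame, continuous, positive definite functions on $\mathbb R^\kappa$. We claim that $a=\int\beta_1\overline{\beta_2}$ is nonnegative and that
$$\int\beta_1(t)^2\,\overline{\beta_2(2t)}\,dt\gtrsim a^{3+2\kappa}.\tag{3}$$
Write $\beta_i(t)=\int\mu_i(\xi)e^{i\xi\cdot t}d\xi$. The $\mu_i$ are nonnegative, with bounded integrals and bounded Lipschitz constants. Also $a=(2\pi)^\kappa\int\mu_1\mu_2$.

The region where $\min(\mu_1,\mu_2)<a/C$ contributes at most half of this integral, if $C$ is large enough. So both $\mu_i$ are $\gtrsim a$ at some point, and hence on a ball of radius $\gtrsim a$. The left side of (3) is a positive constant times
$$\iint\mu_1(\xi)\mu_1(\xi')\mu_2\Big(\frac{\xi+\xi'}2\Big)\,d\xi\,d\xi' .$$
Restricting $\xi$ and $\xi'$ to that ball proves (3).

In each variable $t_i$ separately, $b$ is the autocorrelation of an $L^2$ function. So it is continuous and positive definite in that variable, and the same holds for its powers and dilates. Put
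$$M_i=\int b(t)^{2^i}\,\overline{b(2t_1,\dots,2t_i,t_{i+1},\dots,t_r)}\,dt .$$
Apply (3) in $t_i$, and Jensen's inequality in the other variables. This gives $M_i\gtrsim M_{i-1}^{3+2\kappa}$. Finally, $M_0=E_r(G)$, and $M_r$ is the quantity in (2). ∎

### Reduction to plane waves

**Proposition 5.** Let $\zeta:\mathbb R^m\to\mathbb R^m$ be a polynomial map of degree at most $d$. Let $F_j$ be Borel functions with $|F_j|\le1$, and suppose that
$$\delta=\int_{[0,1]^m}\Big|\int e^{i\zeta(x)\cdot h}\prod_jF_j(\pi_jx,\pi_jh)\,w(h)\,dh\Big|\,dx>0.$$
Then there are

- a polynomial map $\zeta'$ of degree at most $d$ with $\zeta'^{\,\rm top}=N\zeta^{\rm top}$ for some integer $N\ge1$,
- Borel maps $\xi_j:\mathbb R^{\kappa_j}\to\mathbb R^{\kappa_j}$,
- a number $\delta'\gtrsim\delta^C$,

such that, for a fixed ball $B$,
$$\Big|\Big\{x\in B:\Big|\zeta'(x)+\sum_j\pi_j^T\xi_j(\pi_jx)\Big|\le1/\delta'\Big\}\Big|\ge\delta'.\tag{4}$$

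*Proof.* Call a quantity *large* if its modulus is $\gtrsim\delta^C$ for some bounded $C$. A *stage-$\ell$ integral* is one of the form
$$\iint a(x)e^{i\zeta'(x)\cdot h}\prod_{j\le\ell}e^{i\xi_j(\pi_jx)\cdot\pi_jh}\prod_{j>\ell}F'_j(\pi_jx,\pi_jh)\,W(h)\,dh\,dx .$$
Here $a$ and $W$ are tame, $W$ has bounded $C^{m+1}$ norm, $|F_j'|\le1$, and $\zeta'$ is as in the statement.

By hypothesis some stage-$0$ integral is large. We show that a large stage-$(\ell-1)$ integral produces a large stage-$\ell$ integral.

*Step 1: the dual function.* Write $\pi=\pi_\ell$, $H=H_\ell$ and $\kappa=\kappa_\ell$. Write the integrand as $\Theta(x,h)F'_\ell(\pi x,\pi h)$. Fix a linear right inverse $J$ of $\pi$, and put
$$D_y(u)=D(y,u)=\iint_{H\times H}\Theta(Jy+p,Ju+q)\,dp\,dq .$$
Normalize the measure on $H$ so that $\iint\Theta(x,h)\,G(\pi x,\pi h)=\iint DG$ for all bounded $G$. The function $D$ is tame and $\iint|D|$ is large. By Cauchy–Schwarz, so is
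$$\iint|D|^2=\iint\Theta(x,h)\overline{D_{\pi x}(\pi h)}\,dh\,dx.\tag{5}$$

*Step 2: control by a Gowers norm.* Let $r=n+1$. We claim that, for fixed $x$ and tame $G$,
$$\Big|\int\Theta(x,h)G(\pi h)\,dh\Big|^{2^r}\lesssim\int|b^G_r|\lesssim E_r(G)^{1/2}.\tag{6}$$
By (T), for each $j\ne\ell$ with $1\le j\le n$, the map $\pi$ has a right inverse $J_j$ with range in $H_j$. Put $J_0=J_\ell=J$.

Replace $h$ by $h+\sum_{j=0}^nJ_ju_j$, and average over $u_j\in[0,1]^\kappa$. The variable $h$ may still be restricted to a bounded ball. Now expand $W$ by Fourier inversion, using $\|\widehat W\|_1\lesssim1$.

The factor with index $j\ne\ell$ does not depend on $u_j$. The remaining exponentials split into functions of single variables $u_j$. So, for fixed $h$ and fixed frequency, $G(\pi h+\sum u_j)$ is multiplied only by bounded functions that each omit one of the $r$ variables $u_j$.

Apply Cauchy–Schwarz once in each $u_j$. This is the box-norm inequality. It bounds the $2^r$th power of the modulus of the $u$-average by a constant times the nonnegative quantity
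$$\iint\Delta_{u_0'-u_0}\cdots\Delta_{u_n'-u_n}G\Big(\pi h+\sum u_j\Big)\,du\,du' .$$
Apply Hölder's inequality in $h$, and extend the integration over $\pi h$ to all of $\mathbb R^\kappa$. The result is $\iint b_r^G(u'-u)\,du\,du'\le\int|b_r^G|$. This proves (6).

By (5), (6) and Hölder's inequality, $\int E_{n+1}(D_y)\,dy$ is large.

*Step 3: lowering the degree.* Apply Lemma 4 for $r=n+1,n,\dots,2$ in turn. Each time, integrate in $y$, use Jensen's inequality, and fix a bounded $z$ by pigeonholing.

Write $G^{+}=G$ and $G^-=\overline G$. We obtain a function
$$\tilde D_y(u)=\prod_{i=0}^{M}D(y,a_iu+z_i)^{\epsilon_i}$$
for which $\int E_1(\tilde D_y)\,dy$ is large. Here $M$, the $a_i$ and the $z_i$ are bounded, $\epsilon_i=\pm$, and $(a_0,z_0,\epsilon_0)=(1,0,+)$. The step of order $r$ multiplies $\sum\epsilon_ia_i$ by $2^r-2$. Therefore
$$\sum_i\epsilon_ia_i=\prod_{r=2}^{n+1}(2^r-2)\ge1.\tag{7}$$

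Since $E_1(G)\lesssim\|\widehat G\|^2_\infty$, there are Borel functions $\xi_\ell(y)$ and $\omega(y)$, with $|\omega|=1$, such that
$$\iint\tilde D_y(u)\,\omega(y)e^{i\xi_\ell(y)\cdot u}\,du\,dy$$
is large. For measurability, let $\xi_\ell(y)$ be the first frequency in an enumeration of $\mathbb Q^\kappa$ that attains at least half the supremum.

*Step 4: unfolding.* Use the factor $i=0$ to return to the variables $(x,h)$. Expand the other factors as
$$D(\pi x,a_i\pi h+z_i)=\iint_{H\times H}\Theta(x+p,\ a_ih+Jz_i+q)\,dp\,dq .$$
Only bounded $p,q$ contribute. Fixing them by pigeonholing, we find bounded $p_i,q_i\in\mathbb R^m$, with $p_0=q_0=0$, such that
$$\iint\omega(\pi x)e^{i\xi_\ell(\pi x)\cdot\pi h}\prod_{i=0}^M\Theta(x+p_i,a_ih+q_i)^{\epsilon_i}\,dh\,dx$$
is large. This is a stage-$\ell$ integral, for the following reasons.

- The new polynomial is $\sum_i\epsilon_ia_i\zeta'(x+p_i)$. By (7), its top part is a positive integer multiple of $\zeta^{\rm top}$.
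- For $j<\ell$, the new frequency is $\sum_i\epsilon_ia_i\xi_j(\pi_jx+\pi_jp_i)$.
- For $j>\ell$, the factors with index $j$ multiply to a function of $(\pi_jx,\pi_jh)$.
- The copies of $W$ multiply to the new weight. All remaining factors depend only on $x$.

After $n$ rounds we have a large stage-$n$ integral, of modulus $\delta_1$ say. Put $\Xi(x)=\zeta'(x)+\sum\pi_j^T\xi_j(\pi_jx)$. Integrating in $h$ gives
$$\delta_1\lesssim\int_B(1+|\Xi(x)|)^{-1}dx.$$
This implies (4), with $\delta'$ a small constant times $\delta_1$. ∎

### Proof of A(3)

We first combine the two propositions. Let $c$ be a cycle, and suppose in Proposition 5 that
$$\Big|\sum_s c(s)\,s\cdot\zeta^{\rm top}(s)\Big|\ge R.$$
The function $g=-\delta'\sum\pi_j^T\xi_j\circ\pi_j$ satisfies (1) with $v_s=c(s)s$. Indeed,
$$s\cdot\pi_j^T\xi_j(\pi_j(x+\sigma s))=\pi_js\cdot\xi_j(\pi_jx+\sigma\pi_js)$$
depends on $s$ only through $\pi_js$. Apply Proposition 3 to $\delta'\zeta'$ and $g$. With (4), it gives $\delta'\lesssim(\delta'R)^{-\gamma}$. Consequently
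$$\delta\lesssim R^{-\gamma'}\tag{8}$$
for some $\gamma'>0$, uniformly in $\zeta$ and the $F_j$.

We now prove (O). We may assume that $|f_j|\le1$, that $\|\eta\|_{C^1}\le1$, and that $\lambda$ is large and positive. By a partition of unity, we may also assume that $\eta$ is supported in a fixed compact subset of the interior of one cube $Q$ from Lemma 1.

Replace $x$ by $x+\lambda^{-2/3}h$, and average against $w(h)$. Taylor expansion in $h$ bounds the integral in (O) by
$$C\lambda^{-1/3}+C\int_Q\Big|\int e^{i\lambda^{1/3}\nabla\phi(x)\cdot h}\prod_jf_j(\pi_jx+\lambda^{-2/3}\pi_jh)\,w(h)\,dh\Big|\,dx .$$

Divide $Q$ into cubes $x_0+\rho[0,1]^m$, where $\lambda^{1/3}\rho^{k-1/2}\asymp1$. On each of them,
$$\lambda^{1/3}\nabla\phi(x_0+\rho x)=\zeta(x)+O(\rho^{1/2}),$$
where $\zeta$ is the Taylor polynomial of degree $k-1$ of the left side. Euler's identity for homogeneous polynomials gives
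$$\Big|\sum_sc(s)\,s\cdot\zeta^{\rm top}(s)\Big|=k\lambda^{1/3}\rho^{k-1}|\phi_{c,k}(x_0)|\gtrsim\rho^{-1/2}.$$
By (8), each small cube contributes $O\big(\rho^m(\rho^{1/2}+\rho^{\gamma'/2})\big)$. There are $O(\rho^{-m})$ cubes, and $\rho$ is comparable to a fixed negative power of $\lambda$. This proves (O). ∎
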